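\documentclass[pra,onecolumn]{revtex4-1}
\usepackage{amsmath,amssymb}
\newcommand{\E}{\mathbb{E}}
\newcommand{\tO}{\tilde O}
\newcommand{\cM}{{\cal M}}
\newcommand{\cV}{{\cal V}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\begin{document}

\title{Thermal fluctuations and the exact miscibility criterion of dilute Bose mixtures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine when a dilute three-dimensional Bose mixture separates at finite temperature, starting from the many-body Hamiltonian and making no decoupling approximation. At temperatures comparable to the condensation temperature, we prove matching upper and lower bounds on the pressure through order $a^{3/2}$ in the scattering lengths. They hold for any number of species, arbitrary masses and repulsive finite-range potentials, including hard spheres, and they are uniform across phase boundaries. For two condensed species we then find the limiting distribution of the local condensate densities in the Gibbs state. The condensates mix when $1-g_{12}/\sqrt{g_1g_2}$ exceeds an explicit threshold proportional to $T(\sqrt{m_2a_2}-\sqrt{m_1a_1})^2$, and separate below it. Just below the threshold, a pure condensate coexists with a mixed one. The threshold vanishes for symmetric mixtures, in agreement with path-integral Monte Carlo results and in contrast with the Hartree-Fock and time-dependent Hartree-Fock-Bogoliubov criteria.
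\end{abstract}

\maketitle

\section{Introduction}

Whether two Bose-Einstein condensates mix is a basic property of a binary quantum gas. It has been examined experimentally in $^{85}$Rb-$^{87}$Rb, $^{87}$Rb-$^{133}$Cs and $^{39}$K-$^{87}$Rb mixtures \cite{Exp}. At zero temperature, mean-field theory gives the condition $g_{12}^2<g_1g_2$ on the coupling constants. Naidon and Petrov \cite{NP} predicted that quantum fluctuations open a narrow window near this threshold, in which a pure phase coexists with a mixed one.

At finite temperature the available theories disagree. Using the time-dependent Hartree-Fock-Bogoliubov (TDHFB) equations, Boudjem\^aa \cite{Boudj} obtained the criterion $g_{12}^2<\bar g_1\bar g_2$. Here $\bar g_j=g_j(1+\tilde m_j/n_{cj})$ contains the ratio of the anomalous density to the condensate density. Hartree-Fock and Popov theories predict that heating can separate a miscible mixture, even a symmetric one \cite{Scha,OGS}. The Popov analysis has been extended to unequal masses and couplings \cite{OG}. Path-integral Monte Carlo simulations of symmetric mixtures, however, show no change of the zero-temperature condition \cite{Spada}.

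The published rigorous results do not decide the question. For mixtures in the thermodynamic limit, Olivieri \cite{Oli} derived the Lee-Huang-Yang ground-state energy, assuming equal masses, soft potentials and miscibility. For one species, the free energy is known to second order at very low temperatures, $T\lesssim gn$ \cite{Hab}. At temperatures of the order of the critical one, it is known to first order in the scattering length \cite{Seir,Yin}, and a recent preprint gives an upper bound that includes the Bogoliubov modes \cite{Up}. The thermal shift of the miscibility boundary is governed by the next term, of order $a^{3/2}$, which Lee and Yang predicted for one species \cite{LY}. This term is needed from both sides, for a mixture, and in a situation where the mean-field minimum is degenerate.

In this paper we prove such an expansion, with no miscibility assumption, and deduce the finite-temperature criterion for phase separation. The criterion is asymptotically exact in the dilute limit. It includes the first correction to $g_{12}^2=g_1g_2$ and identifies the coexisting phases.

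Section \ref{Model} introduces the model and states the equation of state. Section \ref{Stab} states the stability condition and compares it with earlier predictions. In Sec.~\ref{Fluc} we control the fluctuations and bound the pressure from above. Section \ref{Thermo} gives the matching lower bound and proves the stability condition. Section \ref{Concl} contains our conclusions.

\section{Model and equation of state}\label{Model}

We consider $q$ species of bosons with masses $m_j$ in a periodic cube of volume $V$. With $\hbar=k_B=1$, the Hamiltonian is
\begin{equation}
\hat H=\sum_j\int dx\,\frac{\nabla\hat\psi_j^\dagger\cdot\nabla\hat\psi_j}{2m_j}
+\frac12\sum_{i,j}\int dx\,dy\;v_{ij}(x-y)\,
\hat\psi_i^\dagger(x)\hat\psi_j^\dagger(y)\hat\psi_j(y)\hat\psi_i(x).
\end{equation}
The potentials $v_{ij}=v_{ji}$ are radial, take values in $[0,\infty]$ and vanish for $|x|>a$. Their scattering lengths $a_{ij}\le a$ define $g_{ij}=2\pi a_{ij}/m_{ij}$, where $m_{ij}=m_im_j/(m_i+m_j)$. We write $a_j=a_{jj}$ and $g_j=g_{jj}$. The pressure is $P=(T/V)\ln\Tr\exp[-(\hat H-\sum_j\mu_j\hat N_j)/T]$.

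We fix $T$, the masses and an arbitrary constant $C_0$, and assume
\begin{equation}\label{ass}
a_j\ge a/C_0,\qquad |\mu_j|\le C_0a .
\end{equation}
By scaling, $a\to0$ is the limit of small gas parameter at fixed $T/T_c$. The pressure and densities of the saturated ideal gas are
\begin{equation}
P_0=T\zeta(5/2)\sum_j(m_jT/2\pi)^{3/2},\qquad \tilde n_j=\zeta(3/2)(m_jT/2\pi)^{3/2}.
\end{equation}

For $z\in\mathbb C^q$ let $U(z)=\frac12\sum_{i,j}g_{ij}|z_i|^2|z_j|^2-\sum_j\mu_j|z_j|^2$. Averaging $U(\phi+Y)$ over independent complex Gaussians $Y_j$ with $\E|Y_j|^2=\tilde n_j$ gives the Hartree-Fock potential
\begin{equation}\label{W}
W(\phi)=\frac12\sum_{i,j}g_{ij}(|\phi_i|^2+\tilde n_i)(|\phi_j|^2+\tilde n_j)
+\frac12\sum_jg_j\tilde n_j(2|\phi_j|^2+\tilde n_j)-\sum_j\mu_j(|\phi_j|^2+\tilde n_j).
\end{equation}
We regard $\phi$ as a vector in $\mathbb R^{2q}$. Let $W''$ be the real Hessian, and let $m$ be the diagonal matrix in which each $m_j$ appears twice. Define
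\begin{equation}\label{Om}
\cM=m^{1/2}W''m^{1/2},\qquad L=\frac{T}{12\pi}\tr\cM_+^{3/2},\qquad \Omega=W-L,
\end{equation}
where $\cM_+$ is the positive part of $\cM$. The minima of $W$ and $\Omega$ over $\phi$ are called $W_*$ and $\Omega_*$.

\medskip\noindent
{\bf Equation of state.} {\it There are constants $C$ and $a_0>0$, depending only on $q$, $T$, $C_0$ and the masses, such that under (\ref{ass}), for $a<a_0$ and all sufficiently large $V$,}
\begin{equation}\label{EoS}
|P-P_0+\Omega_*|\le C\,a^{3/2+1/64}.
\end{equation}

Since $W=O(a)$ and $L=O(a^{3/2})$, both terms are resolved. The minimum may be degenerate, and some species may be uncondensed.

For example, take $q=2$ with $g_{12}^2/g_1g_2<1$ fixed, and suppose that $W$ is minimal at $|\phi_j|^2=n_j>0$. Equation (\ref{EoS}) then gives
\begin{gather}
P=P_0-W_*+\frac{2T}{3\pi}(r_+^3+r_-^3)+O(a^{3/2+1/64}),\\
2r_\pm^2=m_1g_1n_1+m_2g_2n_2\pm\sqrt{(m_1g_1n_1-m_2g_2n_2)^2+4m_1m_2g_{12}^2n_1n_2}.\nonumber
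\end{gather}
This is the $T\gg gn$ form of the Popov equation of state \cite{OG}, now with a bound on the remainder. For $g_{12}=0$ each species contributes the term of Lee and Yang \cite{LY}.

\section{Stability condition}\label{Stab}

Let $q=2$, and label the species so that $m_1a_1\le m_2a_2$. Fix the ratios $a_j/a$ and the total densities $\rho_j>\tilde n_j$, and put $n_j=\rho_j-\tilde n_j$. We consider the grand-canonical Gibbs state with mean densities $\rho_j$. Its chemical potentials obey (\ref{ass}), as shown in Sec.~\ref{Local}. Define
\begin{equation}
\epsilon=1-\frac{g_{12}}{\sqrt{g_1g_2}},\qquad y=\sqrt{g_1}\,n_1+\sqrt{g_2}\,n_2 .
\end{equation}
At $\epsilon=0$, the condensate densities that can coexist in mean-field theory form the segment
\begin{equation}\label{seg}
n(x)=\left(\frac{(1-x)y}{\sqrt{g_1}},\,\frac{xy}{\sqrt{g_2}}\right),\qquad 0\le x\le1 .
\end{equation}
The prescribed densities correspond to $x_0=\sqrt{g_2}\,n_2/y$. The inverse healing length $r(x)$ on the segment is given by $r(x)^2=m_1g_1n_1(x)+m_2g_2n_2(x)$. We write $r_1=r(0)$ and $r_2=r(1)$, so that $r_1\le r_2$. The threshold is
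\begin{equation}\label{crit}
\boxed{\;\epsilon_c(x)=\frac{4T}{3}\left(\sqrt{m_2a_2}-\sqrt{m_1a_1}\right)^2
\frac{r(x)+2r_1}{[r(x)+r_1]^2}\;}
\end{equation}
It is proportional to $\sqrt a$ and nonincreasing in $x$.

To say what mixing means, we need a local observable. Throughout, $\gamma$ is a smooth radial function with $0\le\gamma\le1$, equal to 1 on the unit ball and to 0 outside the ball of radius 2. Let $\hat a_{jp}$ annihilate a particle of species $j$ and momentum $p$. Choose $\ell_0=a^{-\alpha}$ with any fixed $0<\alpha<3/4$; this length may be much larger than the healing length $a^{-1/2}$. The local condensate densities are the commuting operators
\begin{equation}\label{loc}
\hat n_{cj}=\hat\phi_j^\dagger\hat\phi_j,\qquad \hat\phi_j=V^{-1/2}\sum_p\gamma(\ell_0p)\,\hat a_{jp}.
\end{equation}

\medskip\noindent
{\bf Miscibility criterion.} {\it Let first $V\to\infty$ and then $a\to0$, with $\epsilon/\sqrt a$ tending to a limit in $[-\infty,\infty]$.

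(i) If $\lim[\epsilon-\epsilon_c(x_0)]/\sqrt a>0$, the joint distribution of $(\hat n_{c1},\hat n_{c2})$ converges to the point $(n_1,n_2)$. The condensates mix.

(ii) If $\lim[\epsilon-\epsilon_c(x_0)]/\sqrt a<0$, it converges to the two points $n(0)$ and $n(x_*)$, with weights $1-x_0/x_*$ and $x_0/x_*$. The condensates separate. Here $x_*\in(x_0,1]$ solves $\lim[\epsilon-\epsilon_c(x_*)]/\sqrt a=0$, and $x_*=1$ if there is no solution.}
\medskip

For fixed $\epsilon\ne0$, the condition $g_{12}^2<g_1g_2$ is therefore exact in the dilute limit at every fixed temperature below both condensation temperatures.

If $m_1a_1=m_2a_2$, the correction of order $\sqrt a$ vanishes as well. This agrees with the simulations of Ref.~\cite{Spada}. The TDHFB criterion behaves differently. For a symmetric, balanced mixture near threshold and $T\gg gn$, the anomalous densities of Ref.~\cite{Boudj} give $\tilde m_1+\tilde m_2\simeq-m_1Tr/2\pi$, and hence a nonzero shift of order $\sqrt a$. Hartree-Fock theory also gives such a shift, because its fluctuation term, proportional to $\sum_j(m_jg_jn_j)^{3/2}$, varies along (\ref{seg}). Both shifts are excluded by (i).

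If $m_1a_1<m_2a_2$, thermal fluctuations separate mixtures that satisfy $g_{12}^2<g_1g_2$. For $\epsilon_c(1)<\epsilon<\epsilon_c(x_0)$, a pure condensate of the species with the smaller $m_ja_j$ coexists with a mixed condensate. This is the thermal counterpart of the mixed bubbles of Ref.~\cite{NP}. A linear stability analysis does not locate the threshold: the spinodal, obtained from Eq.~(\ref{h2}) below, lies at $\epsilon=T(\sqrt{m_2a_2}-\sqrt{m_1a_1})^2/r(x_0)<\epsilon_c(x_0)$.

\section{Quantum and thermal fluctuations}\label{Fluc}

In the proof of (\ref{EoS}) we set $T=1$ and $\Lambda=\ln(1/a)$. We write $A\lesssim B$, or $A=\tO(B)$, when $|A|\le C\Lambda^CB$. The volume is taken large at fixed $a$, so momentum sums are replaced by $\int_p=\int d^3p/(2\pi)^3$. All estimates are uniform under (\ref{ass}).

The Gibbs variational principle reads
\begin{equation}
-P=\inf_\Gamma\omega(\Gamma),\qquad
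V\omega(\Gamma)=\Big\langle\hat H-\sum_j\mu_j\hat N_j\Big\rangle_\Gamma-S(\Gamma),
\end{equation}
where $S$ is the entropy and $\Gamma$ has finite energy and particle number. Since $S$ is concave, we may take $\Gamma$ translation invariant. This section bounds $\omega$ from below.

Two elementary facts will be used repeatedly. First, put $\cV=m^{-1/2}\cM_+m^{-1/2}\ge0$. For a unit vector $\nu$ and any $t$,
$$0\le W(\phi+t\nu)+W(\phi-t\nu)-2W_*\le2[W(\phi)-W_*]+t^2\,\nu\cdot W''(\phi)\nu+Cat^4 .$$
Optimizing over $t$ bounds the negative part of $W''$, so
\begin{equation}\label{neg}
\|\cV(\phi)-W''(\phi)\|\le C\sqrt{a\,[W(\phi)-W_*]}.
\end{equation}
Second, for $M,\kappa\ge0$,
\begin{equation}\label{int}
\frac12\int_p\left[\ln\Big(1+\frac{M}{p^2+\kappa}\Big)-\frac{M}{p^2+\kappa}\right]
=-\frac{(M+\kappa)^{3/2}-\kappa^{3/2}-\frac32M\kappa^{1/2}}{12\pi},
\end{equation}
and the integrand is nonpositive. We shall take $\kappa=2a^2\max_jm_j$.

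\subsection{Short-range correlations}

We first replace the potentials by the couplings $g_{ij}$. Completing a square with the scattering solution is an established device \cite{FS,Brooks}. Here we complete it with bounded operators, which removes the need for prior control of regions of high density.

Let $f_{ij}$ be the zero-energy scattering solution. It is radial and nondecreasing, obeys $0\le f_{ij}\le1$, equals $1-a_{ij}/|x|$ for $|x|\ge a$, and satisfies $\int(|\nabla f_{ij}|^2/2m_{ij}+v_{ij}f_{ij}^2)=g_{ij}$ \cite{LSSY}. Truncating $v_{ij}$ at a finite height lowers $\hat H$, and the scattering lengths converge as the height grows. No constant below depends on the height, so in this subsection we may assume that $v_{ij}$ is bounded. With $\sigma_{ij}=v_{ij}f_{ij}\ge0$ and its Fourier transform $\sigma_{ij}(p)$, the scattering equation gives
\begin{equation}\label{scat}
g_{ij}=\int\sigma_{ij}=\int v_{ij}f_{ij}^2+2m_{ij}\int_p\frac{\sigma_{ij}(p)^2}{p^2}.
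\end{equation}

Let $\chi_p=\gamma(p/\Lambda)$ and introduce the smoothed fields
\begin{equation}
\hat z_j(y)=V^{-1/2}\sum_p\chi_p\,\hat a_{jp}\,e^{ip\cdot y},\qquad
c_0=[\hat z_j(y),\hat z_j^\dagger(y)]\asymp\Lambda^3 .
\end{equation}
The operator $\hat n_y=c_0^{-1}\sum_j\hat z_j^\dagger(y)\hat z_j(y)$ counts the particles in these $q$ modes. With $K=\Lambda^4$ and $h_K(n)=\min(1,K/n)$, set
\begin{equation}
\hat A_{ij}(y)=\hat z_i(y)\hat z_j(y),\qquad \hat B_{ij}(y)=\hat A_{ij}(y)\,h_K(\hat n_y).
\end{equation}
In the number basis one finds $\|\hat B_{ij}\|\le c_0K$ and $\|[\hat z_k(y),\hat B_{ij}(y)]\|\le Cc_0^{3/2}K$. Any annihilation operator of species $k$ is a multiple of $\hat z_k(y)$ plus an operator that commutes with $\hat B_{ij}(y)$. Hence, for a normalized vector $\Psi$ and a one-particle function $\varphi$,
\begin{equation}\label{comm}
\|\hat\psi_k(x)\hat B_{ij}(y)\Psi\|\lesssim\|\hat\psi_k(x)\Psi\|+1,\qquad
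\|\hat\psi_k^\dagger(\varphi)\hat B_{ij}(y)\Psi\|\lesssim\|\hat\psi_k(\varphi)\Psi\|+\|\varphi\|_2 .
\end{equation}
We denote by $N$ the mean total particle number, and by $N_>$ the mean number with $|p|>\Lambda$.

The weights $\theta_{ij}=m_{ij}/m_i$ satisfy $\theta_{ij}+\theta_{ji}=1$. The interaction energy therefore equals $\sum_{i,j}\theta_{ij}\iint v_{ij}\|\hat\psi_j(y)\hat\psi_i(x)\Psi\|^2$. Expanding $v_{ij}\|\hat\psi_j(y)\hat\psi_i(x)\Psi-f_{ij}(x-y)\hat B_{ij}(y)\Psi\|^2\ge0$, we bound it from below by
\begin{equation}\label{sq1}
\sum_{i,j}\theta_{ij}\int dy\left[2\,{\rm Re}\big\langle\hat B_{ij}\Psi,\hat\psi_j\,(\sigma_{ij}*\hat\psi_i)\Psi\big\rangle
-\|\hat B_{ij}\Psi\|^2\int v_{ij}f_{ij}^2\right],
\end{equation}
with all operators taken at $y$. In the convolution we split $\hat\psi_i=\hat z_i+(\hat\psi_i-\hat z_i)$.

{\it High momenta.} Write $E_{ip}=p^2/2m_i=t_{ip}+d_{ip}$, with $t_{ip}=E_{ip}\min(1,\Lambda/2|p|)$. The part of (\ref{sq1}) containing $\hat\psi_i-\hat z_i$ is $2\,{\rm Re}\sum_{i,p}\langle J_{ip},\hat a_{ip}\Psi\rangle$, where
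$$J_{ip}=(1-\chi_p)\sum_j\theta_{ij}\,\sigma_{ij}(p)\,V^{-1/2}\int dy\,e^{-ip\cdot y}\,\hat\psi_j^\dagger(y)\hat B_{ij}(y)\Psi .$$
Together with the kinetic energy $\sum d_{ip}\|\hat a_{ip}\Psi\|^2$, it is at least $-\sum_{i,|p|>\Lambda}\|J_{ip}\|^2/d_{ip}$. Normal ordering gives
\begin{align}\label{sq2}
\sum_{|p|>\Lambda}\frac{\|J_{ip}\|^2}{d_{ip}}={}&\sum_j\theta_{ij}^2\,G_{ijj}(0)\int dy\,\|\hat B_{ij}(y)\Psi\|^2\\
&+\sum_{j,k}\theta_{ij}\theta_{ik}\iint dy\,dy'\,G_{ijk}(y-y')
\big\langle\hat\psi_k(y')\hat B_{ij}(y)\Psi,\hat\psi_j(y)\hat B_{ik}(y')\Psi\big\rangle.\nonumber
\end{align}
Here $G_{ijk}=\sigma_{ij}*\sigma_{ik}*G_i$, and $G_i$ has Fourier transform $(1-\chi_p)^2/d_{ip}$. This transform is a smooth symbol of order $-2$. So $G_i$ decays rapidly at infinity, and $\|G_i\|_1\le C\Lambda^{-2}$ by scaling. Thus $\|G_{ijk}\|_1\le Ca^2$, and by (\ref{comm}) the second line of (\ref{sq2}) is $\tO(a^2(N+V))$.

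For the first line we use $1/d_{ip}\le(1+\Lambda/|p|)/E_{ip}$ for $|p|>\Lambda$. We also have $\int_{|p|>\Lambda}\sigma_{ij}(p)^2|p|^{-3}\lesssim a^2$, from $|\sigma_{ij}(p)|\le g_{ij}$ for $|p|<1/a$ and from (\ref{scat}) for $|p|>1/a$. Since $\theta_{ij}m_i=m_{ij}$, Eq.~(\ref{scat}) then yields
\begin{equation}
\int v_{ij}f_{ij}^2+\theta_{ij}G_{ijj}(0)\le g_{ij}+\tO(a^2).
\end{equation}

{\it Low momenta.} It remains to treat $\langle(\sigma_{ij}*\hat z_i)^\dagger\hat B_{ij}\Psi,\hat\psi_j\Psi\rangle$. We have $|\sigma_{ij}(p)-g_{ij}|\le Ca^3p^2$. By (\ref{comm}) and the Cauchy-Schwarz inequality, replacing $\sigma_{ij}*\hat z_i$ by $g_{ij}\hat z_i$ costs $\tO(a^3(N+V))$. In the same way, replacing $\hat\psi_j$ by $\hat z_j$ then costs $\tO(a\sqrt{(N+V)N_>})$.

Finally, $\hat B^\dagger\hat A+\hat A^\dagger\hat B-\hat B^\dagger\hat B=\hat A^\dagger\hat A\,(2h_K-h_K^2)$. We arrive at
\begin{gather}\label{op}
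\langle\hat H\rangle\ge\sum_{j,p}t_{jp}\langle\hat a_{jp}^\dagger\hat a_{jp}\rangle+\int dy\,\langle\hat I(y)\rangle
-\tO\Big(a^2(N+V)+a\sqrt{(N+V)N_>}\Big),\\
\hat I(y)=\frac12\sum_{i,j}g_{ij}\,\hat A_{ij}^\dagger\hat A_{ij}\,\big[2h_K(\hat n_y)-h_K(\hat n_y)^2\big].\nonumber
\end{gather}
The error is concave in $(N,N_>)$, so (\ref{op}) also holds for mixed states.

\subsection{Reduction to a classical field}

For a function $\Phi$ on $\mathbb C^q$, let ${\rm Op}(\Phi)=\int\Phi(\sqrt{c_0}\beta)|\beta\rangle\langle\beta|\,d^{2q}\beta/\pi^q$, where $|\beta\rangle$ are the coherent states of the modes $\hat z_j(y)/\sqrt{c_0}$. Let $\Phi_0$ be the polynomial for which ${\rm Op}(\Phi_0)$ is the normally ordered $U(\hat z)$. Equivalently, the average of $\Phi_0$ over Gaussian shifts of variance $c_0$ is $U$. Thus $\Phi_0=U+O(ac_0(|z|^2+c_0))$.

Put $R=\Lambda^3$. Since $g_{ij}\ge0$ and $g_j\ge a/C$, we have $\Phi_0\ge a\Lambda|z|^2$ for $|z|\ge R/8$. Define $\Phi=\Phi_0$ for $|z|\le R$ and $\Phi=a\Lambda|z|^2$ otherwise. Then
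\begin{equation}\label{symb}
\hat I(y)-\sum_j\mu_j\hat z_j^\dagger\hat z_j\ge{\rm Op}(\Phi).
\end{equation}
Indeed, both sides are diagonal in the occupation numbers. If their sum $n$ is at most $K$, the left side equals ${\rm Op}(\Phi_0)$, and $\Phi_0\ge\Phi$. If $n>K$, the left side is at least $ac_0^2Kn/C\asymp a\Lambda^{10}n$, while the right side is at most $Ca(\Lambda^{12}+\Lambda^4n)$.

As in Ref.~\cite{Seir}, we measure the distance to an ideal gas by the relative entropy. Let
$$\Gamma_0\propto\exp\Big[-\sum_{j,p}(t_{jp}+a^2)\hat a_{jp}^\dagger\hat a_{jp}\Big],\qquad s=S(\Gamma\|\Gamma_0)/V .$$
The pressure of $\Gamma_0$ is $P_0+O(a^2)$, and its densities are $\tilde n_j+O(a)$. Its modes with $|p|>\Lambda/2$ contribute less than any power of $a$. The variational principle therefore gives $N_>\le Vs+\ln\Tr\Gamma_0e^{\hat N_>}\le V(s+a^2)$.

Let $\beta_{jp}$, $|p|\le2\Lambda$, be distributed according to the Husimi function of $\Gamma$, and set $z_j(y)=V^{-1/2}\sum_p\chi_p\beta_{jp}e^{ip\cdot y}$. Then $\langle{\rm Op}(\Phi)\rangle=\E\,\Phi(z(y))$. Replacing $\mu_j\hat N_j$ by $\mu_j\int\hat z_j^\dagger\hat z_j$ costs $O(aN_>)$. With $\rho=N/V$, Eqs.~(\ref{op}) and (\ref{symb}) give
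\begin{equation}\label{cl}
\omega\ge-P_0+s+\E\,\Phi(z)-\tO\Big(a^2(1+\rho)+as+a\sqrt{(1+\rho)s}\Big).
\end{equation}

The Husimi function of $\Gamma_0$ is Gaussian, with variances $C_{jp}=(1-e^{-t_{jp}-a^2})^{-1}$. Relative entropy does not increase under a quantum channel \cite{Lind}. So the relative entropy of the two Husimi functions is at most $Vs$, a fact also used in Ref.~\cite{LNR}.

Talagrand's inequality \cite{Tal} states that any probability measure can be coupled to the standard Gaussian with mean square distance at most twice their relative entropy. After rescaling, it lets us write $\beta=\beta^0+\beta^1$, where $\beta^0$ has the Gaussian law and $\E\sum|\beta^1_{jp}|^2/C_{jp}\le Vs$. Applying a random translation makes the coupling stationary. Since $p^2\chi_p^2C_{jp}\lesssim1$, we obtain
\begin{equation}\label{split}
z=X+u,\qquad \E|\nabla u|^2\lesssim s .
\end{equation}
The field $X$ is Gaussian, with spectral density $\chi_p^2C_{jp}\lesssim1/(p^2+a^2)$. It is not independent of $u$. Estimating a field theory through such a decomposition is the idea of Barashkov and Gubinelli \cite{BG}.

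\subsection{Size of the fluctuations}

The variance of $X_j(y)$ is $c_0+\tilde n_j+O(a)$. Hence $\E\,\Phi_0(\phi+X)$ is the function (\ref{W}) with $\tilde n_j$ shifted by $O(a)$. This shift changes $\Omega$ by $O(a^2)$ on bounded sets, and the minimizers of $\Omega$ are bounded. We therefore keep the symbol $W$ for the shifted function in this section. In terms of Wick powers of $X$,
\begin{equation}\label{wick}
\Phi_0(u+X)=\sum_{l=0}^4\frac1{l!}\,W^{(l)}(u)\cdot:\!X^l\!:\;.
\end{equation}

Let $\vartheta(u)=\gamma(4u/R)$ and define
\begin{equation}
w(u)=\vartheta\,[W(u)-W_*]+(1-\vartheta)\,a|u|^2,\qquad F(u)=\vartheta\,W'(u),\qquad e=\E\,w(u).
\end{equation}
Then $w\ge0$ and $a|u|^2\le C(a+w)$. The functions $\vartheta W^{(l)}$ and their derivatives are $\tO(a)$, and so are the second and third derivatives of $w$. Moreover $|F|^2\lesssim aw$, because $W-W_*$ is nonnegative and has Hessian $\tO(a)$ for $|u|\le R$.

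Suppose that $|X|\le R/8$. If $|u|\le R/2$, then $\Phi(z)=\Phi_0(z)$. If $|u|\ge R/4$, then $\Phi(z)\ge a\Lambda|z|^2\ge W_*+a|u|^2$. Consequently
$$\Phi(z)\ge\vartheta\,\Phi_0(z)+(1-\vartheta)(W_*+a|u|^2).$$
For $|X|>R/8$ this inequality fails by at most $Ca(R+|X|)^4$. That event has probability $O(e^{-\Lambda^3/C})$ and is negligible. With (\ref{wick}),
\begin{equation}\label{Phi}
\E\,\Phi(z)\ge W_*+e+\E\,F\cdot X+\sum_{l=2}^4\frac1{l!}\,\E\big[\vartheta W^{(l)}(u)\cdot:\!X^l\!:\big]-O(a^2).
\end{equation}

Let $Z$ and $Y$ be jointly stationary fields, and let $S_Y$ be the spectral density of $Y$. The Cauchy-Schwarz inequality in momentum space gives, for $\lambda\ge0$,
\begin{equation}\label{dual}
|\E\,Z\cdot Y|^2\le\big(\E|\nabla Z|^2+\lambda\,\E|Z|^2\big)\int_p\frac{S_Y(p)}{p^2+\lambda}.
\end{equation}
With $\lambda=a$ we get $|\E\,F\cdot X|\lesssim a^{3/4}\sqrt{s+e}$. For $l=2,3,4$, the spectral density of $:\!X^l\!:$ is an $l$-fold convolution. It is $\tO(1/|p|)$ and vanishes for $|p|>8\Lambda$. With $\lambda=a^2$, the sum in (\ref{Phi}) is therefore $\tO(a\sqrt s+a^2)$.

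Also $\rho\le\E|z|^2+N_>/V\lesssim1+e/a+s$. Inserting these bounds into (\ref{cl}) gives
$$\omega+P_0-W_*\ge(s+e)\big[1-\tO(a^{1/2})\big]-\tO\big(a^{3/4}\sqrt{s+e}+a^2\big).$$
If $\omega+P_0-W_*>a^{3/2}$, the desired bound on $\omega$ already holds, because $\Omega_*\le W_*$. Otherwise
\begin{equation}\label{apr}
s+e\lesssim a^{3/2},\qquad \omega\ge-P_0+W_*+s+e+\E\,F\cdot X-\tO(a^{7/4}).
\end{equation}
We assume (\ref{apr}) for the rest of this section.

\subsection{Gaussian fluctuations}

It remains to find the sharp coefficient of $a^{3/2}$. We expand about a local value of $u$, so that nothing has to be assumed about which phase is present. Set
\begin{equation}
\delta=\frac1{60},\qquad \ell\asymp a^{-1/2-2\delta},\qquad k=a^{1/2-3\delta},\qquad \eta=a^{1/4-9\delta/2},
\end{equation}
and tile the box with cubes of side $\ell$. A bar denotes the average over a cube, and $\E$ now includes the spatial average. The subscripts $<$ and $>$ denote the parts of a field with $|p|\le k$ and $|p|>k$.

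Call a cube good if $\overline{|\nabla u|^2+w(u)}\le a^{3/2-5\delta}$, and let $1_g$ be the indicator of the good cubes. By (\ref{apr}), a cube is bad with probability $\tO(a^{5\delta})$. On a good cube, let $\phi$ be $\bar u$ rounded to the lattice $a\mathbb Z^{2q}$, and put $\tilde u=u-\phi$ and $\cV=\cV(\phi)$. On a bad cube put $\phi=\tilde u=0$ and $\cV=\cM_+=0$. The Sobolev and Poincar\'e inequalities give
\begin{equation}
\big(\,\overline{|\tilde u|^6}\,\big)^{1/6}\le C\eta,\qquad
\overline{\tilde u}=O(a),\qquad \E|\tilde u|^2\lesssim a^{1/2-4\delta}.
\end{equation}
In addition $|\phi|\le C$, since $a|u|^2\le C(a+w)$.

On a good cube, Taylor's formula gives $\overline{w(u)}=w(\phi)+\frac12\overline{\tilde u\cdot W''(\phi)\tilde u}+\tO(a\eta^3)$. It follows that $w(\phi)\lesssim a\eta^2$, and then $\|\cV-W''(\phi)\|\lesssim a\eta$ by (\ref{neg}). Hence
\begin{gather}
e\ge\E\big[1_gw(\phi)+\tfrac12\,\tilde u\cdot\cV\tilde u\big]-\tO(a\eta^3),\label{e}\\
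F(u)=W'(\phi)+\cV\tilde u+{\cal R},\qquad \overline{|{\cal R}|^2}\lesssim a^2\eta^4
\quad\text{on good cubes}.\label{F}
\end{gather}
Here $a\eta^3=a^{3/2+3\delta/2}$. Averaging (\ref{F}) over the cube shows that $\E\,1_g|W'(\phi)|^2\lesssim ae+a^2\eta^4\lesssim a^{5/2}$.

The spectral densities give $\E|X_<|^2\lesssim k$, $\E|\overline{X_<}|^2\lesssim\ell^{-1}$ and $\E|\overline{:\!X_<^2\!:}|^2\lesssim\ell^{-2}$. The difference between $\E\,F\cdot X$ and $\E\,\tilde u\cdot\cV X_<$ consists of four terms:
\begin{align*}
|\E\,F\cdot X_>|&\lesssim a\sqrt{s/k}\lesssim a^{3/2+3\delta/2},\\
|\E\,(1-1_g)F\cdot X_<|&\lesssim\sqrt{ae}\,\sqrt{ka^{5\delta}}\lesssim a^{3/2+\delta},\\
|\E\,1_gW'(\phi)\cdot\overline{X_<}|&\lesssim a^{5/4}\ell^{-1/2}\lesssim a^{3/2+\delta},\\
|\E\,1_g{\cal R}\cdot X_<|&\lesssim a\eta^2\sqrt k\lesssim a^{3/2+\delta}.
\end{align*}
The first line uses (\ref{dual}) with $\lambda=0$, and the second uses the Gaussian tails of $X_<$.

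Next we write
$$\tfrac12\,\tilde u\cdot\cV\tilde u+\tilde u\cdot\cV X_<=\tfrac12(\tilde u+X_<)\cdot\cV(\tilde u+X_<)-\tfrac12X_<\cdot\cV X_< .$$
On good cubes $\tilde u+X_<=z_<-\phi+u_>$, and $\E|u_>|^2\lesssim s/k^2\lesssim a^{1/2+6\delta}$. Dropping $u_>$ thus costs $\tO(a\cdot a^{1/4+3\delta}\cdot a^{1/4-2\delta})=\tO(a^{3/2+\delta})$. Since $\cV$ is constant on cubes, the product $X_<X_<$ in the last term may be replaced by its expectation, at a cost $\tO(a/\ell)$. For $|p|\le k$, each real component of $X_j$ has spectral density $C_{jp}/2$, with
\begin{equation}\label{cov}
\frac{m_j}{p^2+\kappa}\le\frac{C_{jp}}2\le\frac{m_j}{p^2}+\frac12 .
\end{equation}
As $ak^3$ is negligible, we obtain
\begin{equation}\label{quad}
e+\E\,F\cdot X\ge\E\Big[1_gw(\phi)+\frac12(z_<-\phi)\cdot\cV(z_<-\phi)-\frac12\int_{|p|\le k}\frac{\tr\cM_+}{p^2}\Big]-\tO(a^{3/2+\delta}).
\end{equation}

We now use the term $s$ in (\ref{apr}). Label each cube as bad, or by its value of $\phi$. Each label takes $O(a^{-2q})$ values. Conditioning on all labels therefore raises the mean relative entropy of the law of $\beta$ by at most $\tO(V\ell^{-3})=\tO(Va^{3/2+6\delta})$.

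For fixed labels, put $Q=\frac12\int(z_<-\phi)\cdot\cV(z_<-\phi)$. The conditional relative entropy plus the conditional mean of $Q$ is at least $-\ln\E_0e^{-Q}$, where $\E_0$ is the Gaussian average. Because $\cV\ge0$, the shift by $\phi$ can only reduce this Gaussian integral. With (\ref{cov}) and $D=1_{|p|\le k}/(p^2+\kappa)$, we find
\begin{align}\label{GT}
-2\ln\E_0e^{-Q}&\ge\ln\det\big(1+D^{1/2}\cM_+D^{1/2}\big)
=\int_0^\infty\frac{d\tau}\tau\Tr\Big[e^{-\tau D^{-1}}-e^{-\tau(D^{-1}+\cM_+)}\Big]\nonumber\\
&\ge\int_0^\infty\frac{d\tau}\tau\Tr\Big[e^{-\tau D^{-1}}\big(1-e^{-\tau\cM_+}\big)\Big]
=\int dx\int_{|p|\le k}\tr\ln\Big(1+\frac{\cM_+(x)}{p^2+\kappa}\Big).
\end{align}
The second inequality is the Golden-Thompson inequality $\Tr e^{A+B}\le\Tr e^Ae^B$ \cite{GT}, with $D^{-1}\to+\infty$ on $|p|>k$.

Combine (\ref{apr}), (\ref{quad}) and (\ref{GT}). Replacing $p^{-2}$ by $(p^2+\kappa)^{-1}$ in (\ref{quad}) costs $O(a^2)$. By (\ref{int}), the two momentum integrals then add up to at least $-L(\phi)-O(a^2)$ on each good cube. Good cubes thus contribute $\Omega(\phi)$, and bad cubes contribute $W_*\ge\Omega_*$. Therefore
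\begin{equation}\label{lower}
\omega\ge-P_0+\Omega_*+\E\,1_g[\Omega(\phi)-\Omega_*]-\tO(a^{3/2+1/60}).
\end{equation}
The expectation is nonnegative, which proves the upper bound on $P$ in (\ref{EoS}).

\section{Thermodynamics}\label{Thermo}

\subsection{Trial state}

Let $\phi$ now be a minimizer of $\Omega$, and $\cV=\cV(\phi)$. Then $W(\phi)-W_*\le L(\phi)\le Ca^{3/2}$, so $\|\cV-W''(\phi)\|\le Ca^{5/4}$ by (\ref{neg}).

Let ${\cal C}_p$ be the $2q\times2q$ diagonal matrix with entries $\frac12(e^{E_{jp}+a^2}-1)^{-1}$. Let $z=\phi+Y$, where $Y$ is the centered Gaussian field with modes $|p|\le\Lambda$ and spectral density $({\cal C}_p^{-1}+\cV)^{-1}$. The moments of $z$ and of its derivatives are $O(1)$. We start from the mixture of coherent states $\Gamma_1=\E\,|z\rangle\langle z|$.

For $\phi=0$ and $\cV=0$, this mixture is the ideal Gibbs state of the modes $|p|\le\Lambda$ at chemical potential $-a^2$. By monotonicity, the relative entropy of $\Gamma_1$ with respect to that state is at most the relative entropy of the two Gaussian measures. Writing $\hat H_0$ for the kinetic energy, we get
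$$\frac{\langle\hat H_0\rangle_{\Gamma_1}-S(\Gamma_1)}V\le-P_0+\frac12\int_{|p|\le\Lambda}\tr\Big[\ln(1+{\cal C}_p\cV)-{\cal C}_p\cV(1+{\cal C}_p\cV)^{-1}\Big]+O(a^2).$$
The local covariance is changed by $\Delta=\int_{|p|\le\Lambda}[({\cal C}_p^{-1}+\cV)^{-1}-{\cal C}_p]=O(a^{1/2})$. Thus
$$\E\,U(z)=W(\phi)+\tfrac12\tr(W''\Delta)+O(a^2)=W(\phi)+\tfrac12\tr(\cV\Delta)+O(a^{7/4}).$$

The two fluctuation terms add up to $\frac12\int\tr[\ln(1+{\cal C}_p\cV)-{\cal C}_p\cV]$, which is nonincreasing in ${\cal C}_p$. We use ${\cal C}_p\ge(1-C\sqrt a)\,m/(p^2+\kappa)$ for $|p|\le a^{1/4}$, and ${\cal C}_p\ge0$ elsewhere. The tail $|p|>a^{1/4}$ of (\ref{int}) is $O(a^{7/4})$, so
\begin{equation}\label{G1}
\frac{\langle\hat H_0\rangle_{\Gamma_1}-S(\Gamma_1)}V+\E\,U(z)\le-P_0+\Omega_*+O(a^{7/4}).
\end{equation}

The state $\Gamma_1$ lacks pair correlations. Let $b=a^{1/3}$ and $\tilde f_{ij}(x)=1-[1-f_{ij}(x)]\gamma(x/b)^2$, and put ${\cal E}_{ij}=|\nabla\tilde f_{ij}|^2/2m_{ij}+v_{ij}\tilde f_{ij}^2$. The properties of $f_{ij}$ give
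\begin{gather}\label{ft}
\int{\cal E}_{ij}=g_{ij}+O(a^2/b),\qquad \int|x|\,{\cal E}_{ij}\lesssim a^2,\\
\int(1-\tilde f_{ij}^2)\le Cab^2,\qquad \int|\nabla\tilde f_{ij}|\le Cab,\qquad
\int\frac{|\nabla\tilde f_{ij}|^2}{1-\tilde f_{ij}^2}\le Cb.\nonumber
\end{gather}
For the last bound, note that the integrand is at most $4|\nabla(\gamma\sqrt{1-f_{ij}})|^2$, and that $1-f_{ij}\ge a_{ij}/2b$ for $|x|\le2b$.

Multiplying by a Jastrow factor would make the entropy hard to control in a large box. Instead, we remove particles. In each configuration, mark every pair $\{l,l'\}$ independently with probability $1-\tilde f_{ll'}^2$, where $\tilde f_{ll'}$ is the pair function of the two particles at their separation. Let $p_{\cal D}$ be the probability that ${\cal D}$ is the set of particles in marked pairs. Since $\sum_{\cal D}p_{\cal D}=1$, the map $\Psi\mapsto(\sqrt{p_{\cal D}}\,\Psi)_{\cal D}$ is an isometry into the product of two Fock spaces, one for the kept particles and one for ${\cal D}$. Apply it to $\Gamma_1$, and call the two reduced states $\Gamma_2$ and $\Gamma_{\cal D}$. Subadditivity gives
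\begin{equation}\label{sub}
S(\Gamma_2)\ge S(\Gamma_1)-S(\Gamma_{\cal D}).
\end{equation}
Our trial state is $\Gamma_2$.

{\it Energy.} Let $F_l=\prod_{l'\ne l}\tilde f_{ll'}$. For $l\notin{\cal D}$, the probability $p_{\cal D}$ depends on $x_l$ only through the factor $F_l^2$, and $\sum_{{\cal D}\not\ni l}p_{\cal D}=F_l^2$. Hence
$$\sum_{{\cal D}\not\ni l}|\nabla_l(\sqrt{p_{\cal D}}\,\Psi)|^2=|\nabla_l(F_l\Psi)|^2 .$$
In the state $|z\rangle$, the positions form Poisson processes with intensities $|z_j|^2$. The kinetic energy of the kept particles of species $i$ is therefore the Poisson average of
$$\frac1{2m_i}\int dx\,|\nabla(z_iF_x)|^2=\frac1{2m_i}\int dx\Big[F_x^2|\nabla z_i|^2+\tfrac12(1-F_x^2)\nabla^2|z_i|^2+|z_i|^2|\nabla F_x|^2\Big],$$
where $F_x\le1$ is the product of pair functions for a particle of species $i$ added at $x$. The Poisson averages obey
$$\langle1-F_x^2\rangle\le\sum_j(1-\tilde f_{ij}^2)*|z_j|^2,\qquad
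\langle|\nabla F_x|^2\rangle\le\sum_j|\nabla\tilde f_{ij}|^2*|z_j|^2+\Big(\sum_j|\nabla\tilde f_{ij}|*|z_j|^2\Big)^2 .$$
Both members of a pair are kept with probability at most $\tilde f_{ll'}^2$, which bounds the potential energy. Using (\ref{ft}),
\begin{align}\label{G2}
\langle\hat H\rangle_{\Gamma_2}&\le\langle\hat H_0\rangle_{\Gamma_1}+\frac12\sum_{i,j}\iint{\cal E}_{ij}(x-y)\,\E|z_i(x)|^2|z_j(y)|^2+CVab^2\nonumber\\
&\le\langle\hat H_0\rangle_{\Gamma_1}+\frac V2\sum_{i,j}g_{ij}\,\E|z_i|^2|z_j|^2+\tO(Va^{5/3}).
\end{align}

{\it Entropy.} The density of removed particles is $O(ab^2)=O(a^{5/3})$, so the change in $\sum_j\mu_jN_j$ is negligible. The number $\sqrt{p_{\cal D}}$ is the norm of a block of the unit vector $\bigotimes_{\{l,l'\}}(\tilde f_{ll'},(1-\tilde f_{ll'}^2)^{1/2})$. Therefore
$$\sum_{\cal D}|\nabla_l(\sqrt{p_{\cal D}}\,\Psi)|^2\le|\nabla_l\Psi|^2+|\Psi|^2\sum_{l'\ne l}\frac{|\nabla\tilde f_{ll'}|^2}{1-\tilde f_{ll'}^2},$$
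and the kinetic energy of $\Gamma_{\cal D}$ is $O(V)$. The variational principle for the operator $a^2\hat H_0+5\Lambda\hat N$ now gives
\begin{equation}\label{SD}
S(\Gamma_{\cal D})\le\langle a^2\hat H_0+5\Lambda\hat N\rangle_{\Gamma_{\cal D}}+CVa^{-3}e^{-5\Lambda}\lesssim Va^{5/3}.
\end{equation}

Equations (\ref{G1}) and (\ref{sub})--(\ref{SD}) yield
\begin{equation}\label{upper}
-P\le\omega(\Gamma_2)\le-P_0+\Omega_*+\tO(a^{5/3}).
\end{equation}
Together with (\ref{lower}), this proves the equation of state (\ref{EoS}).

\subsection{Local densities and phase separation}\label{Local}

We now prove the criterion of Sec.~\ref{Stab}.

{\it Chemical potentials.} Consider the convex function $P-\sum_j\mu_j\rho_j$ on the square $|\mu_j|\le C_0a$. At $\mu=0$ it is at most $P_0+o(a)$. Evaluate $\Omega$ at $|\phi_j|^2=n_j+n_{\min}\,{\rm sgn}\,\mu_j$, where $n_{\min}=\min(n_1,n_2)$. By (\ref{EoS}), the function is then at least $P_0+n_{\min}\sum_j|\mu_j|-C'a-o(a)$, with $C'$ independent of $C_0$. For large $C_0$ its minimum is thus interior, and the Gibbs state there has mean densities $\rho_j$.

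{\it Distribution of the local densities.} By (\ref{upper}), this state satisfies (\ref{apr}) and (\ref{lower}). In the notation of Sec.~\ref{Fluc},
\begin{equation}\label{conc}
\E\,1_g[\Omega(\phi)-\Omega_*]=o(a^{3/2}).
\end{equation}
Let $\pi_a$ be the law of $(|\phi_1|^2,|\phi_2|^2)$ on the good cubes. Its support is bounded uniformly in $a$.

The Husimi variable of the operator $\hat\phi_j$ in (\ref{loc}) is $z_j$ filtered by $\gamma(\ell_0p)$. The filtered $X$ has variance $O(1/\ell_0)$, and filtering changes $u$ by $\tO(\ell_0^2a^{3/2})$ in mean square. Both tend to zero, as do $\E|\tilde u|^2$ and the probability of a bad cube. Given a value $c_1n$ of $\hat n_{cj}$, where $c_1=[\hat\phi_j,\hat\phi_j^\dagger]\to0$, the squared Husimi variable has mean $c_1(n+1)$ and variance $c_1^2(n+1)$. Hence the joint law of $(\hat n_{c1},\hat n_{c2})$ has the same limit points as $\pi_a$.

The mean of $\pi_a$ tends to $(n_1,n_2)$. Indeed,
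$$\rho_j=\E|z_j|^2-c_0+o(1)=\tilde n_j+\E|u_j|^2+2\,{\rm Re}\,\E\,u_j^*X_j+o(1).$$
The cross term is $\tO(a^{1/4})$, by (\ref{dual}) with $\lambda=a$. The bad cubes contribute $o(1)$ to $\E|u_j|^2$, because $|u|^2\le C(1+w/a)$.

{\it Leading order.} For arbitrary condensate densities $n_1',n_2'$, use the coordinates $y'=\sqrt{g_1}n_1'+\sqrt{g_2}n_2'$ and $x=\sqrt{g_2}n_2'/y'$. Up to a constant,
\begin{equation}\label{yx}
\Omega=\tfrac12y'^2-y'[\lambda_1(1-x)+\lambda_2x]-\epsilon\,y'^2x(1-x)-L,
\end{equation}
where $\lambda_j=O(\sqrt a)$ depends on the chemical potentials. Pass to a subsequence along which $\pi_a\to\pi$, and along which $\epsilon$ and $\lambda_j/\sqrt a$ converge. By (\ref{conc}), each point in the support of $\pi$ is a limit of points with $\Omega-\Omega_*=o(a^{3/2})$. In particular, it minimizes $\lim\Omega/a$, which is a quadratic function of $(n_1',n_2')$.

If $\lim\epsilon>0$, this function is strictly convex. So $\pi$ is a point mass, which is (i).

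If $\lim\epsilon<0$, it is strictly concave in $x$, so its minimizers lie on the axes, with at most one on each. The mean of $\pi$ forces both to occur. Equality of the two minima gives them the same $y'$, which must equal $y$. This is (ii) with $x_*=1$.

If $\epsilon\to0$, the function is convex, so the mean $(n_1,n_2)$ of $\pi$ is a minimizer too. It is an interior point, and hence $\lambda_j/y\to1$. The minimizers therefore form the segment (\ref{seg}).

{\it Selection along the segment.} We continue with the case $\epsilon\to0$ and restore $T$. On the segment, the limit of $\cM/a$ has rank one, with nonzero eigenvalue $4r(x)^2/a$. Thus $L=(2T/3\pi)r(x)^3+o(a^{3/2})$ as the segment is approached. Compare a near minimizer of (\ref{yx}) with the other points having the same $y'$. This shows that $\pi$ is supported on the minimizers of the limit of
\begin{equation}
\frac{h(x)-y(\lambda_2-\lambda_1)x}{a(|\epsilon|+\sqrt a)},\qquad
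h(x)=-\epsilon y^2x(1-x)-\frac{2T}{3\pi}r(x)^3 .
\end{equation}
The coefficient of the linear term stays bounded, since otherwise $\pi$ would sit at one endpoint. We may assume that it converges.

Using $r(x)^2=(1-x)r_1^2+xr_2^2$ and $r_2^2-r_1^2=\sqrt{4\pi}\,y\,(\sqrt{m_2a_2}-\sqrt{m_1a_1})$, we find
\begin{gather}
h''(x)=2y^2\left[\epsilon-\frac{T(\sqrt{m_2a_2}-\sqrt{m_1a_1})^2}{r(x)}\right],\label{h2}\\
h(0)-h(x)+xh'(x)=\epsilon y^2x^2-\frac T{3\pi}(r-r_1)^2(r+2r_1)=y^2x^2[\epsilon-\epsilon_c(x)].\label{tan}
\end{gather}
From here on, $h$ and $\epsilon-\epsilon_c$ stand for their rescaled limits.

In both cases (i) and (ii), $h''$ either has a strict sign or is strictly increasing. So $h$ minus a linear function has at most two minimizers. If there are two, one is $x=0$, and the other minimizes the chord slope $[h(x)-h(0)]/x$. By (\ref{tan}), the derivative of this slope has the sign of $\epsilon-\epsilon_c(x)$, which is nondecreasing in $x$.

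If $\epsilon>\epsilon_c(x_0)$, two minimizers would both lie below $x_0$. This is incompatible with the mean $x_0$ of $\pi$. So $\pi$ is the point mass at $x_0$.

If $\epsilon<\epsilon_c(x_0)$, Eq.~(\ref{tan}) shows that the tangent at $x_0$ passes above $h(0)$, so $x_0$ is not a minimizer. Then $\pi$ is carried by $0$ and $x_*$, and its mean fixes the weights.

In every case the limit does not depend on the subsequence. This proves the criterion.

\section{Conclusion and outlook}\label{Concl}

We have derived the pressure of a dilute Bose mixture through order $a^{3/2}$ at temperatures of the order of the condensation temperature. The result holds for arbitrary masses and on both sides of the miscibility boundary. For two species it gives the threshold (\ref{crit}) and the compositions of the coexisting phases. Thermal fluctuations leave the boundary unchanged at order $\sqrt a$ exactly when $m_1a_1=m_2a_2$. Otherwise they favor separation and produce a window of partial miscibility.

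These statements are asymptotic. They do not establish long-range order or a singularity of the pressure at a fixed gas parameter, and the exponent $1/64$ has not been optimized. The criterion does not cover a shrinking neighborhood of the condensation temperature, nor the regime $T\lesssim gn$. An estimate uniform down to $T=0$ would connect (\ref{crit}) with the quantum mixed bubbles of Ref.~\cite{NP}. Attractive interspecies forces, for which the positivity used in (\ref{sq1}) fails, are a second natural extension.

\end{document}
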